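\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fset}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\od}{\overline{\xi}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ap}{\alpha_{\mathrm{p}}}
\newcommand{\chif}{\chi_{\mathrm{f}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{{\bf Optimal Hardness of Approximation\\ for the Orthogonality Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
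\maketitle

\begin{abstract}
The {\em orthogonality dimension} of a graph over $\R$ is the least $t$ such that its vertices can be mapped to nonzero vectors of $\R^t$, with adjacent vertices mapped to orthogonal vectors.
Golovnev and Haviv proved that this quantity is $\NP$-hard to approximate within any factor below $3/2$, and later work extended the hardness to all constant factors.

We prove that for every $\eps>0$, it is $\NP$-hard to distinguish $n$-vertex graphs of orthogonality dimension at most $n^{\eps}$ from those of orthogonality dimension at least $n^{1-\eps}$.
The exponents are optimal and the reduction is deterministic.
The result holds as well over $\C$, for orthogonal subspace representations, and for the quantum chromatic number.
We reduce from projection games with entangled players, whose hardness was recently established.
The main ingredients are a decoding lemma for subspace representations of {\em Kneser graphs} and a {\em condenser} for families of subspaces, built from monotone expanders.
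\end{abstract}

\section{Introduction}

Let $\Fset$ be $\R$ or $\C$, and equip $\Fset^t$ with the standard (Hermitian) inner product.
An {\em orthogonal representation} of a graph $G$ in $\Fset^t$ places a nonzero vector at each vertex so that the two ends of every edge receive orthogonal vectors.
The least $t$ for which this is possible is the {\em orthogonality dimension} $\od(G,\Fset)$.
Such representations go back to the work of Lov\'asz on the Shannon capacity~\cite{Lovasz79}, and they also arise in quantum communication and in quantum graph coloring~\cite{deWolf,MR16}.
The parameter is tied to the chromatic number by
\begin{equation}\label{eq:sandwich}
\log_3 \chi(G) \leq \od(G,\R) \leq \chi(G)
\end{equation}
(see, e.g.,~\cite{Haviv19}).

The complexity of computing $\od(G,\R)$ was raised by Lov\'asz, Saks, and Schrijver~\cite{LSS89}, and Peeters~\cite{Peeters96} proved that the exact problem is $\NP$-hard.
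Golovnev and Haviv~\cite{GH} showed that for an absolute constant $c$ and all large $t$, it is $\NP$-hard to distinguish $\od(G,\R) \leq t$ from $\od(G,\R) \geq 3t/2-c$.
Chawin and Haviv~\cite{CH23} raised the second threshold to $2^{(1-o(1))t/2}$.
Recently, Fei, Minzer, and Wang~\cite{FMW} and OpenAI~\cite{OpenAI} proved that it is $\NP$-hard to distinguish $3$-colorable graphs from graphs whose chromatic number exceeds any given constant.
By~\eqref{eq:sandwich}, the same gap is hard for the orthogonality dimension, which settles the case of constant thresholds.

The present work concerns the dependence of the approximation factor on the number $n$ of vertices.
For the chromatic number, a factor of $n^{1-\eps}$ is $\NP$-hard by the work of H{\aa}stad~\cite{Hastad99}, Feige and Kilian~\cite{FK98}, and Zuckerman~\cite{Zuckerman07}.
This does not carry over to the orthogonality dimension, since~\eqref{eq:sandwich} never certifies a dimension above $\log_3 n$.
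The argument of~\cite{CH23} passes through the logarithm of a chromatic number too.
To our knowledge, hardness within a factor of $n^{\delta}$ was not known for any $\delta>0$.

\subsection{Our Contribution}

\subsubsection{The Hardness of the Orthogonality Dimension}

Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eps>0$ and $\Fset \in \{\R,\C\}$, it is $\NP$-hard to distinguish $n$-vertex graphs $G$ with $\od(G,\Fset) \leq n^{\eps}$ from those with $\od(G,\Fset) \geq n^{1-\eps}$.
\end{theorem}
\noindent
As the orthogonality dimension lies between $1$ and $n$, the exponents cannot be improved.
We derive the theorem from a stronger one, on a parameter introduced by Roberson~\cite{Roberson13}.

\begin{definition}[Projective Packing Number]
A {\em packing} of a graph $G=(V,E)$ in $\C^d$ is a family $(U_v)_{v \in V}$ of subspaces, of arbitrary and possibly zero dimensions, such that $U_v \perp U_{v'}$ for all $\{v,v'\} \in E$.
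The {\em projective packing number} $\ap(G)$ is the supremum of $\frac1d \sum_{v} \dim U_v$ over all $d \geq 1$ and all packings of $G$ in $\C^d$.
\end{definition}

\begin{theorem}\label{thm:packing}
For every $\eps>0$, it is $\NP$-hard to distinguish $n$-vertex graphs $G$ with $\chi(G) \leq n^{\eps}$ from those with $\ap(G) \leq n^{\eps}$.
\end{theorem}
\noindent
Packings in dimension one are independent sets, so Theorem~\ref{thm:packing} also strengthens the $n^{1-\eps}$ hardness of the independence number $\alpha$ and of the chromatic number.

Let $\od_k(G,\Fset)$ be the generalized orthogonality dimension studied in~\cite{Haviv19,GH}, in which every vertex receives a $k$-dimensional subspace instead of a vector.
Complexifying if necessary, we have
\begin{equation}\label{eq:chain}
\frac{n}{\ap(G)} \leq \frac{\od_k(G,\Fset)}{k} \leq \chi(G).
\end{equation}
The projective rank and the quantum chromatic number lie between the same two bounds, and the quantum independence number lies between $\alpha(G)$ and $\ap(G)$ (see~\cite{MR16,Roberson13}). This gives the following.

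\begin{corollary}\label{cor:parameters}
For every $\eps>0$, each of the following is $\NP$-hard to approximate within a factor of $n^{1-\eps}$: the quantity $\od_k(G,\Fset)$ for any $k \geq 1$ and $\Fset \in \{\R,\C\}$, the projective rank, the quantum chromatic number, and the quantum independence number.
\end{corollary}

Our proofs rely on positive semidefiniteness. They do not apply to finite fields or to the minrank parameter, for which we leave the analogue of Theorem~\ref{thm:main} open.

\subsubsection{Creating and Amplifying the Gap}

The only hardness result that we use is that of projection games with classical completeness and with soundness against entangled players.
It is proved in the recent preprints~\cite{LDT26,LIN26} and stated below as Theorem~\ref{thm:games}.
We first turn it into a gap between the projective packing number and the fractional chromatic number $\chif$.
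Recall that $\chif(G) \leq a$ if and only if some random independent set contains each vertex with probability at least $1/a$.

\begin{theorem}\label{thm:constant}
For every integer $k \geq 4$, it is $\NP$-hard to distinguish $N$-vertex graphs $G$ with $\chif(G) \leq 2^{2k+1}$ from those with $\ap(G) \leq 2^{3+k-k^2} \cdot N$.
This holds even if $N$ is required to be a power of two exceeding any given constant.
\end{theorem}
\noindent
The reduction is modeled on the long code tests of H{\aa}stad~\cite{Hastad99} and of Samorodnitsky and Trevisan~\cite{ST00}, and it randomizes the labels in the spirit of~\cite{FK98,Khot01}.
The new point is a soundness analysis that applies to subspaces of any dimension.

The amplification follows the outline of Zuckerman's proof for the chromatic number~\cite{Zuckerman07}: expanders give a polynomial gap, and a somewhere condenser improves its exponent.
The condensers of~\cite{BKSSW,Zuckerman07} are analyzed by additive combinatorics, which concerns sets, whereas we need a statement about subspaces.

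\begin{definition}[Sparse Families]
A finite family $(U_x)_{x \in \mathcal X}$ of subspaces of $\C^d$ is {\em $L$-sparse} if $\sum_x \dim(U_x \cap W) \leq L \cdot \dim W$ for every subspace $W$ of $\C^d$.
Its {\em image} under a map $f:\mathcal X \to \mathcal Y$ is the family whose member indexed by $y \in \mathcal Y$ is $\sum_{x: f(x)=y} U_x$.
\end{definition}

\begin{theorem}\label{thm:condenser}
For every $\eps \in (0,1/2)$ there exist $\theta>0$ and positive integers $m,c$ such that for every sufficiently large $r$, one can compute in time $2^{O(r)}$ linear maps $f_1,\ldots,f_c : \Fset_2^{mr} \to \Fset_2^r$ with the following property.
Let $\rho \in [\eps,1-\eps]$ and $d \geq 1$, and let $(U_x)_{x \in \Fset_2^{mr}}$ be a family of subspaces of $\C^d$ whose image under every $f_i$ is $2^{\rho r}$-sparse. Then
\[ \sum_x \dim U_x \leq 2^{(\rho-\theta) m r} \cdot d. \]
\end{theorem}
\noindent
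For $d=1$, the closest earlier construction is that of Li and Zhong~\cite{LZ23}, who obtained linear somewhere condensers from dimension expanders.
We work directly with the monotone expanders of Bourgain and Yehudayoff~\cite{BY13}.
Dvir and Shpilka~\cite{DS11} turned monotone expanders into dimension expanders by tracking leading coordinates, and in our proof the chain rule for quantum entropy plays that role.

\subsection{Outline}
Section~\ref{sec:constant} contains the proof of Theorem~\ref{thm:constant}.
In Section~\ref{sec:poly} we amplify its gap to a fixed power of the number of vertices.
In Section~\ref{sec:condenser} we prove Theorem~\ref{thm:condenser} and deduce Theorems~\ref{thm:main} and~\ref{thm:packing} and Corollary~\ref{cor:parameters}.

Throughout, $\log$ is to base $2$, projections are orthogonal, and $\preceq$ is the positive semidefinite order.
We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Frobenius norms.
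We will use the fact that the projections $P,Q$ onto subspaces $U,W$ satisfy $\dim(U \cap W) \leq \tr(PQ)$.

\section{A Constant Gap from Kneser Graphs}\label{sec:constant}

This section is devoted to Theorem~\ref{thm:constant}.
The gadget in the reduction is the Kneser graph on all subsets of a finite set, with disjoint sets adjacent. We begin by showing how to decode its packings.

\subsection{Linear Algebra Lemma}

\begin{lemma}\label{lem:kneser}
Let $\Omega$ be a finite set, and let $(U_F)_{F \subseteq \Omega}$ be subspaces of $\C^d$ with projections $P_F$, such that $U_F \perp U_{F'}$ whenever $F \cap F' = \emptyset$.
Then there exist matrices $M_x \succeq 0$, $x \in \Omega$, with $\sum_x M_x \preceq I$, such that for every $H \subseteq \Omega$, a uniformly random subset $F$ of $H$ satisfies
\[ \Ex_{F \subseteq H}\, P_F \preceq \sum_{x \in H} M_x. \]
\end{lemma}

\begin{proof}
For $S \subseteq \Omega$, let $Q_S$ be the projection onto $\sum_{F \subseteq S} U_F$, and put $A(S) = Q_S - Q_{\Omega \setminus S}$.
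The two projections have orthogonal ranges. Hence $A(S)^2 \preceq I$, and $A(S) P_F = P_F$ for all $F \subseteq S$.
Consider the Fourier expansion $A(S) = \sum_{T \subseteq \Omega} (-1)^{|S \cap T|} \widehat A_T$, whose coefficients are Hermitian.
Since $A(\Omega \setminus S) = -A(S)$, we have $\widehat A_\emptyset = 0$, and Parseval's identity gives $\sum_T \widehat A_T^2 \preceq I$.
Thus the matrices $M_x = \sum_{T \ni x} \widehat A_T^2/|T|$ satisfy $\sum_x M_x \preceq I$.

Fix $H$, and for $F \subseteq H$ define
\[ A_H(F) = \Ex_{S \subseteq \Omega \setminus H}\, A(F \cup S) = \sum_{T \subseteq H} (-1)^{|F \cap T|} \widehat A_T. \]
We have $A_H(F) P_F = P_F$, and so $P_F = A_H(F) P_F A_H(F) \preceq A_H(F)^2$.
Averaging over $F$ gives $\Ex_{F \subseteq H} P_F \preceq \sum_{T \subseteq H} \widehat A_T^2 \preceq \sum_{x \in H} M_x$.
\end{proof}

\subsection{Projection Games}

A {\em projection game} with alphabets $\Sigma,\Lambda$ is an explicitly given distribution on triples $(u,w,\pi)$.
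Here $u$ and $w$ are questions to the first and second player, and $\pi$ is a partial map from $\Sigma$ to $\Lambda$.
The game is {\em satisfiable} if there are labels $\ell(u) \in \Lambda$ and $\ell(w) \in \Sigma$ such that $\pi(\ell(w)) = \ell(u)$ for every triple in the support.
Its {\em entangled value} is
\[ \val^* = \sup\; \Ex_{(u,w,\pi)} \sum_{\sigma \in \dom \pi} \big\langle \phi, (A^u_{\pi(\sigma)} \otimes B^w_\sigma) \phi \big\rangle, \]
where the supremum is over all $d$, all unit vectors $\phi \in \C^d \otimes \C^d$, and all positive semidefinite matrices with $\sum_{y \in \Lambda} A^u_y = \sum_{\sigma \in \Sigma} B^w_\sigma = I$.
Allowing these sums to be $\preceq I$ does not change the supremum.

\begin{theorem}[{\cite[Section~6.2]{LDT26}}]\label{thm:games}
For every $\delta>0$ there exist fixed finite alphabets for which it is $\NP$-hard to distinguish satisfiable projection games from those with $\val^* \leq \delta$.
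\end{theorem}
\noindent
The statement for some $\delta<1$ is also proved in~\cite[Appendix~A]{LIN26}, and it extends to every $\delta>0$ by the parallel repetition theorem of Dinur, Steurer, and Vidick~\cite[Theorem~1]{DSV}.
We use the soundness condition in the following form.

\begin{fact}\label{fact:collision}
Suppose that $\val^* \leq \delta$, and let $M^w_\sigma \succeq 0$ be $d \times d$ matrices with $\sum_\sigma M^w_\sigma \preceq I$ for all $w$.
Then the matrices $N^u_y = \Ex_{(w,\pi) \mid u} \sum_{\sigma \in \pi^{-1}(y)} M^w_\sigma$ satisfy $\Ex_u \sum_y \tr \big((N^u_y)^2\big) \leq \delta d$.
\end{fact}

\begin{proof}
Take $A^u_y = N^u_y$, $B^w_\sigma = (M^w_\sigma)^T$, and $\phi = d^{-1/2} \sum_i e_i \otimes e_i$, and use the identity $\langle \phi, (A \otimes M^T) \phi \rangle = \tr(AM)/d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:constant}}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
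Put $\gamma = 2^{-k}$, and consider a game from Theorem~\ref{thm:games} with $\delta = \gamma^{k+1}$.
For a constant $R$ chosen below, let $\Omega = \Sigma \times [R]$, and extend every $\pi$ to the partial map $\widetilde\pi(\sigma,i) = (\pi(\sigma),i)$ from $\Omega$ to $\Lambda \times [R]$.
Draw a tuple $v = (u,F,(w_j,\pi_j,F_j)_{j \in [k]})$ as follows.
\begin{enumerate}
\item Draw $u$ from the game, and form $F \subseteq \Lambda \times [R]$ by including each element independently with probability $\gamma$.
\item Independently for each $j \in [k]$, draw $(w_j,\pi_j)$ conditioned on $u$, and let $F_j$ be a uniformly random subset of $\widetilde\pi_j^{-1}(F)$.
\end{enumerate}
There are polynomially many tuples in the support, and their probabilities $p_v$ can be computed efficiently.

Call such a tuple {\em balanced} if for all $y \in \Lambda$ and all $\sigma_j \in \pi_j^{-1}(y)$, $j \in [k]$, at least $2^{-2k-1} R$ indices $i \in [R]$ satisfy $(\sigma_j,i) \in F_j$ for every $j$.
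Once the questions, the maps, and the $\sigma_j$ are fixed, each index has this property independently with probability $\gamma 2^{-k} = 2^{-2k}$.
By the Chernoff bound, $v$ is unbalanced with probability at most $|\Sigma|^k \exp(-2^{-2k}R/8)$, and we choose $R$ to make this at most $1/2$.

Two tuples $v,v'$ {\em conflict} if $w_j = w'_{j'}$ and $F_j \cap F'_{j'} = \emptyset$ for some $j,j'$.
Let $N$ be the least power of two exceeding the number of balanced tuples, $2^{k^2}$, and the given constant.
If some balanced tuple conflicts with itself, output the complete graph on $N$ vertices.
Otherwise, choose for the balanced tuples integers $0 \leq n_v \leq 4Np_v$ with sum $N$. This is possible because $\sum_v \lfloor 4Np_v \rfloor \geq 2N-N$.
Output the graph $G$ that has $n_v$ copies of each balanced $v$, two vertices being adjacent if their tuples conflict.

\medskip\noindent{\bf Completeness.}
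Suppose that the labels $\ell$ satisfy the game.
For $i \in [R]$, let $I_i$ consist of the balanced tuples with $(\ell(w_j),i) \in F_j$ for all $j$.
No two members of $I_i$, distinct or not, conflict, and every balanced tuple lies in at least $2^{-2k-1}R$ of these sets.
Hence no balanced tuple conflicts with itself, and $\chif(G) \leq 2^{2k+1}$.

\medskip\noindent{\bf Soundness.}
Suppose that $\val^* \leq \delta$.
A complete graph has $\ap=1$, so we may assume that no balanced tuple conflicts with itself.
Take a packing of $G$ in $\C^d$, and let $U_v$ be the sum of the subspaces of the copies of $v$, with $U_v=0$ if there are none.
It suffices to show that
\begin{equation}\label{eq:goal}
\Ex_v \dim U_v \leq 2^{1+k-k^2} d,
\end{equation}
because the total dimension of the packing is at most $4N \cdot \Ex_v \dim U_v$.

For a question $w$ and $S \subseteq \Omega$, let $U^w_S$ be the sum of the $U_v$ over all $v$ with $(w_j,F_j) = (w,S)$ for some $j$.
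For each $w$, Lemma~\ref{lem:kneser} applies to this family and gives matrices $M^w_x$, $x \in \Omega$.
For $z \in \Lambda \times [R]$, put
\[ N^u_z = \Ex_{(w,\pi) \mid u} \sum_{x \in \widetilde\pi^{-1}(z)} M^w_x, \]
so that $\sum_z N^u_z \preceq I$.
Applying Fact~\ref{fact:collision} to the matrices $\sum_i M^w_{(\sigma,i)}$ and dropping nonnegative cross terms, we get $\Ex_u \sum_z \tr((N^u_z)^2) \leq \delta d$.
Consequently, the matrix $D = \sum_z (\mathbf{1}_{z \in F} - \gamma) N^u_z$ satisfies $\Ex_{u,F} \tr(D^2) \leq \gamma \delta d$.
Let $W_0 = W_0(u,F)$ be spanned by the eigenvectors of $D$ with eigenvalue at most $\gamma$.
Its codimension is at most $\tr(D^2)/\gamma^2$, and hence at most $\gamma^k d$ in expectation.

Now fix $u$ and $F$.
The $k$ subspaces $U^{w_j}_{F_j}$ are independent random variables, and by Lemma~\ref{lem:kneser} the expected projection onto each of them is at most $\sum_{z \in F} N^u_z \preceq \gamma I + D$.
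Therefore every fixed subspace $W \subseteq W_0$, with projection $Q$, satisfies
\[ \Ex \dim \big(W \cap U^{w_j}_{F_j}\big) \leq \tr\big(Q(\gamma I + D)\big) \leq 2\gamma \dim W. \]
Intersecting $W_0$ with the $k$ subspaces one at a time thus leaves expected dimension at most $(2\gamma)^k d$.
Each of them contains $U_v$, so
\[ \Ex_v \dim U_v \leq \Ex_v \dim(U_v \cap W_0) + \gamma^k d \leq (2\gamma)^k d + \gamma^k d, \]
which implies~\eqref{eq:goal}.
\end{proof}

\section{A Polynomial Gap}\label{sec:poly}

In this section we amplify the gap of Theorem~\ref{thm:constant}.
Both amplification steps of the paper use the following operation.
For a graph $G=(V,E)$ and maps $f_1,\ldots,f_c : \mathcal X \to V$, let $G[f_1,\ldots,f_c]$ be the graph on $\mathcal X$ in which $x$ and $x'$ are adjacent if $\{f_i(x),f_i(x')\} \in E$ for some $i$.

\begin{fact}\label{fact:pullback}
The graph $G' = G[f_1,\ldots,f_c]$ satisfies $\chif(G') \leq \chif(G)^c$.
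Moreover, the image of any packing of $G'$ under any $f_i$ is $\ap(G)$-sparse.
\end{fact}

\begin{proof}
If $I_1,\ldots,I_c$ are independent sets of $G$, then $\bigcap_i f_i^{-1}(I_i)$ is an independent set of $G'$. Drawing the $I_i$ independently proves the first claim.
The image of a packing of $G'$ under $f_i$ is a packing of $G$, and intersecting its members with a subspace $W$ gives a packing of $G$ in $W$. This proves the second claim.
\end{proof}

\subsection{Linear Algebra Lemma}

Sparsity is preserved by invertible linear maps. The next lemma uses this freedom to turn it into a matrix inequality.
It is a variant of the scaling theorems of Barthe~\cite{Barthe98}, Forster~\cite{Forster02}, and Bennett, Carbery, Christ, and Tao~\cite{BCCT}, and we prove it by their variational method.

\begin{lemma}\label{lem:scaling}
Let $L>0$. For every $L$-sparse family $(U_i)$ in $\C^d$ there is an invertible matrix $g$ such that the projections $P_i$ onto the subspaces $gU_i$ satisfy $\sum_i P_i \preceq 2L \cdot I$.
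\end{lemma}

\begin{proof}
Discard the zero subspaces, and let the columns of $B_i$ form a basis of $U_i$. For positive definite $A$, define
\[ \Phi(A) = \sum_i \ln\det(B_i^* A B_i) - 2L \ln\det A + \tr A. \]
We first show that $\Phi$ attains its minimum.

Call a tuple of sets $J_i \subseteq [d]$ {\em admissible} if $|J_i| = \dim U_i$ for all $i$ and $\sum_i |J_i \cap [j]| \leq Lj$ for all $j \in [d]$.
For an ordered orthonormal basis $e$, let $\Delta_i(e,J)$ be the minor on the rows $J$ of the matrix $B_i$ written in the basis $e$.
Let $J_i$ be the set of indices $j$ at which $\dim(U_i \cap \mathrm{span}(e_1,\ldots,e_j))$ increases.
This tuple is admissible by sparsity, and an echelon basis of $U_i$ shows that $\Delta_i(e,J_i) \neq 0$.
Hence the maximum of $\prod_i |\Delta_i(e,J_i)|^2$ over admissible tuples is a positive continuous function of $e$. By compactness, it is bounded below by some $\zeta>0$.

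Let $A$ have eigenvalues $a_1 \leq \cdots \leq a_d$, and let $e$ be a corresponding eigenbasis.
The Cauchy--Binet formula gives $\prod_i \det(B_i^* A B_i) \geq \zeta \prod_j a_j^{n_j}$, where $n_j$ counts the sets containing $j$ in some admissible tuple.
Since $n_1+\cdots+n_j \leq Lj$ and the numbers $-\ln a_j$ are nonincreasing, summation by parts yields $\sum_{j: a_j<1} n_j |\ln a_j| \leq L \sum_{j: a_j<1} |\ln a_j|$. It follows that
\[ \Phi(A) \geq \ln \zeta + L \sum_{j: a_j<1} |\ln a_j| + \sum_{j: a_j \geq 1} (a_j - 2L \ln a_j). \]
The right-hand side tends to infinity if $a_1 \to 0$ or $a_d \to \infty$, so $\Phi$ has a minimizer $g^*g$.

For Hermitian $Z$, the derivative of $\Phi(g^*(I+tZ)g)$ at $t=0$ equals $\tr\big(Z(\sum_i P_i - 2L \cdot I + gg^*)\big)$.
It vanishes for all $Z$, hence $\sum_i P_i = 2L \cdot I - gg^* \preceq 2L \cdot I$.
\end{proof}

\subsection{Derandomized Squaring}

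We now apply derandomized graph products~\cite{AFWZ}, in the form of repeated squaring (cf.~\cite{RV05}).
It is important that the constant $\delta_0$ below does not depend on $\beta$.

\begin{proposition}\label{prop:poly}
There exists $\delta_0 \in (0,1/2)$ such that for every $\beta>0$, it is $\NP$-hard to distinguish graphs $G$ on $2^r$ vertices with $\chif(G) \leq 2^{\beta r}$ from those with $\ap(G) \leq 2^{(1-\delta_0)r}$.
This holds even if $r$ is required to exceed any given constant.
\end{proposition}

\begin{proof}
For an absolute integer $c_0 \geq 1$ and every $N$, one can construct in polynomial time a $2^{c_0}$-regular multigraph on $N$ vertices whose nontrivial normalized eigenvalues are at most $1/2$ in absolute value. (Add loops to the expanders of~\cite[Lemma~2.1]{Dinur07} and take a fixed power.)
Given an $N$-vertex graph $G$ and an integer $t$, place this multigraph on the vertices of $G$.
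Let $\mathcal X$ be the set of its $2^{c_0(t+2)}N$ walks of length $t+2$, let $f_1,f_2$ map a walk to its two ends, and put $G' = G[f_1,f_2]$. We claim that
\begin{equation}\label{eq:square}
\ap(G) \leq 2^{-t-2} N \quad \Longrightarrow \quad \ap(G') \leq 2^{-2t-2} |\mathcal X|.
\end{equation}

Write $\lambda = 2^{-t-2}$, and let $(U_x)$ be a packing of $G'$ in $\C^d$.
By Fact~\ref{fact:pullback}, its images $(U^1_v)$ and $(U^2_v)$ under $f_1$ and $f_2$ are $\lambda N$-sparse.
Apply Lemma~\ref{lem:scaling} to the first image, and let $P_v$ and $Q_v$ be the projections onto $gU^1_v$ and $gU^2_v$.
Then $\Ex_v P_v \preceq 2\lambda I$, and both $\Ex_v \tr P_v$ and $\Ex_v \tr Q_v$ are at most $\lambda d$.
The eigenvalue bound, applied to each matrix entry, gives
\[ \Ex_x \dim U_x \leq \Ex_x \tr\big(P_{f_1(x)} Q_{f_2(x)}\big) \leq \tr(\Ex_v P_v \cdot \Ex_v Q_v) + \lambda \sqrt{\Ex_v \|P_v\|_2^2 \cdot \Ex_v \|Q_v\|_2^2} \leq 3\lambda^2 d, \]
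which proves~\eqref{eq:square}.

Choose $k \geq 4$ such that $t_0 = k^2-k-5$ satisfies $(2k+1)/t_0 \leq \beta$, and take a graph from Theorem~\ref{thm:constant} on $2^{r_0}$ vertices, where $r_0 > t_0$ exceeds the given constant.
Put $t_j = 2^j t_0$, and let $J$ be the least index with $t_J \geq r_0$, so that $t_J < 2r_0$.
Apply the above operation successively with $t = t_0,\ldots,t_{J-1}$.
The resulting graph has $2^r$ vertices, where $r = r_0 + c_0 \sum_{j<J} (t_j+2)$.
Since $\sum_{j<J} t_j = t_J - t_0$, we have
\[ t_J \leq r \leq (2c_0+1)\, t_J. \]
In particular $r = O(r_0)$, and the reduction runs in polynomial time.
In the first case of Theorem~\ref{thm:constant}, Fact~\ref{fact:pullback} gives $\chif \leq 2^{(2k+1)2^J} \leq 2^{\beta t_J} \leq 2^{\beta r}$.
In the second case,~\eqref{eq:square} gives $\ap \leq 2^{r-t_J} \leq 2^{(1-\delta_0)r}$ for $\delta_0 = 1/(2c_0+1)$.
\end{proof}

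\section{Condensing Families of Subspaces}\label{sec:condenser}

In this section we prove Theorem~\ref{thm:condenser} and complete the reduction.
The input of the condenser consists of $m$ blocks of $r$ bits, and each of its maps returns either one block or a string of $r$ parities.
The plan is to show that in a counterexample the blocks are nearly independent.
Monotone expanders then spread their entropy evenly among the parities, so that some output has too much entropy to have a sparse image.

\subsection{Quantum Entropy}

By a {\em state} we mean a finite family $\omega = (\omega_x)$ of positive semidefinite $d \times d$ matrices of total trace one.
It describes a classical variable $X$ together with a quantum register $E$.
For a function $Y=f(X)$, put $\omega_y = \sum_{x: f(x)=y} \omega_x$ and $S(Y) = -\sum_y \tr(\omega_y \log \omega_y)$.
For functions $Y,Z$ of $X$, the conditional entropy is $H(Y \mid Z,E) = S(Y,Z) - S(Z)$, written $H(Y \mid E)$ when $Z$ is constant.
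It obeys the chain rule by definition.

For a function $O(x)$ whose values are Hermitian matrices, put $\langle O \rangle = \sum_x \tr(\omega_x O(x))$ and $\|O\|_\omega = \langle O^2 \rangle^{1/2}$.
The latter is a Euclidean norm when all $\omega_x$ are positive definite.
By the spectral theorem there is a real random variable $\xi$, the outcome of {\em measuring} $O$, such that $\Ex\, \varphi(\xi) = \langle \varphi(O) \rangle$ for all functions $\varphi$.

We need the operator monotonicity of the logarithm and the following known inequalities.

\begin{fact}\label{fact:entropy}
\begin{enumerate}
\item\label{it:ssa} If $Z'$ is a function of $Z$, then $H(Y \mid Z',E) \geq H(Y \mid Z,E)$.
\item\label{it:pinsker} If $(\sigma_x)$ are positive definite with total trace at most one, then
\[ D(\omega \| \sigma) := \sum_x \tr\big(\omega_x(\log \omega_x - \log \sigma_x)\big) \geq \frac12 \Big( \sum_x \|\omega_x - \sigma_x\|_1 \Big)^2. \]
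\item\label{it:bit} If $Y$ is a bit, then $H(Y \mid Z,E) \geq 1 - 2\sum_z \|\omega_{z,0} - \omega_{z,1}\|_1$, where $(\omega_{z,y})$ is the state of $(Z,Y)$.
\item\label{it:lieb} If $T$ is Hermitian and $(M_s)$ are positive definite with sum $M$, then
\[ \sum_s \tr 2^{T + \log M_s - \log M} \leq \tr 2^T. \]
\end{enumerate}
\end{fact}
\noindent
Item~\ref{it:ssa} is strong subadditivity.
Item~\ref{it:pinsker} is Pinsker's inequality, with the missing trace of $\sigma$ placed in an extra dimension.
Item~\ref{it:bit} holds because conditional entropy is at least conditional min-entropy, which for a bit equals $1-\log(1+\sum_z \|\omega_{z,0} - \omega_{z,1}\|_1)$ by Helstrom's formula.
See~\cite{Tomamichel16,Watrous18} for these results.
Item~\ref{it:lieb} follows by summing over $s$ Lieb's triple matrix inequality~\cite[Theorem~7]{Lieb73},
\[ \tr 2^{T + \log M_s - \log M} \leq \int_0^\infty \tr\big( 2^T (M+tI)^{-1} M_s (M+tI)^{-1} \big)\, dt. \]

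\subsection{Linear Algebra Lemma}

The next lemma is a version of the quantum leftover hash lemma~\cite{RK05} with a variance hypothesis.
Its proof truncates in a pair of eigenbases, using the distribution of Nussbaum and Szko{\l}a~\cite{NS09}.

\begin{lemma}\label{lem:hash}
Let $\tau$ be positive definite with trace one, and let $(C_s)_{s \in \Fset_2^\ell}$ be Hermitian matrices such that the matrices $\sigma_s = 2^{\log \tau - C_s}$ have total trace at most one.
For $\mu>0$, put $V = \sum_s \tr\big(\sigma_s (C_s - \mu I)^2\big)$. Then, for uniform $v \in \Fset_2^\ell$,
\[ \Ex_v \Big\| \sum_s (-1)^{v \cdot s} \sigma_s \Big\|_1 \leq 2^{-\mu/4} + \frac{2\sqrt V}{\mu}. \]
\end{lemma}

\begin{proof}
Take spectral decompositions $\tau = \sum_j q_j u_j u_j^*$ and $\sigma_s = \sum_i p_{si} e_{si} e_{si}^*$, and put $a_{sij} = u_j^* e_{si}$.
Since $C_s = \log \tau - \log \sigma_s$, we have
\[ V = \sum_{s,i,j} p_{si} |a_{sij}|^2 \Big( \log \frac{q_j}{p_{si}} - \mu \Big)^2. \]
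In the orthogonal expansion $\sigma_s^{1/2} = \sum_{i,j} \sqrt{p_{si}}\, a_{sij}\, u_j e_{si}^*$, keep only the terms with $p_{si} \leq 2^{-\mu/2} q_j$, and call the result $K_s$.
Every discarded term has $\log(q_j/p_{si}) < \mu/2$, so $\sum_s \|\sigma_s^{1/2} - K_s\|_2^2 \leq 4V/\mu^2$.
By the Cauchy--Schwarz inequality, the matrices $\sigma'_s = K_s \sigma_s^{1/2}$ satisfy $\sum_s \|\sigma_s - \sigma'_s\|_1 \leq 2\sqrt V/\mu$.
They also satisfy
\[ \sum_s \|\tau^{-1/2} \sigma'_s\|_2^2 = \sum_{(s,i,j) \text{ kept}} \frac{p_{si}^2}{q_j} |a_{sij}|^2 \leq 2^{-\mu/2}. \]
Every matrix $A$ has $\|A\|_1 \leq \|\tau^{1/2}\|_2 \|\tau^{-1/2}A\|_2 = \|\tau^{-1/2}A\|_2$.
Hence, by the orthogonality of characters, $\Ex_v \| \sum_s (-1)^{v \cdot s} \sigma'_s \|_1^2 \leq 2^{-\mu/2}$.
The lemma follows from the triangle inequality.
\end{proof}

\subsection{Monotone Expanders}

A partial map from $[r]$ to $[r]$ is {\em monotone} if it is strictly increasing on its domain.

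\begin{theorem}[\cite{BY13}]\label{thm:BY}
There exist constants $D_0$ and $\eta_0>0$ such that for every sufficiently large $r$, there are $D_0$ monotone partial maps $\psi_i$ from $[r]$ to $[r]$ satisfying $|\bigcup_i \psi_i(S)| \geq (1+\eta_0)|S|$ for all $S \subseteq [r]$ with $|S| \leq r/2$.
\end{theorem}

For a partial map $\psi$, let $A_\psi$ be the $r \times r$ matrix with ones at the entries $(j,\psi(j))$, $j \in \dom \psi$, and zeros elsewhere.
Let $J_r$ be the $r \times r$ matrix with all entries $1/r$.

\begin{lemma}\label{lem:sampler}
There is an absolute constant $c_1$ with the following property.
For every $\lambda \in (0,1/2)$ there exists $\kappa \in [\lambda^{c_1},1]$ such that for all sufficiently large $r$, one can compute in time $2^{O(r)}$ a list $\Psi$ of monotone partial maps from $[r]$ to $[r]$, of length independent of $r$, for which $\Ex_{\psi \in \Psi} A_\psi - \kappa J_r$ has operator norm at most $\kappa\lambda$.
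\end{lemma}

\begin{proof}
A monotone partial map is determined by its domain and its image, so the maps of Theorem~\ref{thm:BY} can be found by exhaustive search in time $2^{O(r)}$.
Add to them $D_0$ copies of the identity.
Replace each map $\psi$ in the list by four maps: $\psi$, $\psi^{-1}$, the identity outside the domain of $\psi$, and the identity outside its image. Call the new list $\Psi_0$.

The four matrices obtained from $\psi$ sum to twice a symmetric stochastic matrix.
Hence $P = 2\,\Ex_{\psi \in \Psi_0} A_\psi$ is symmetric and stochastic, and the copies of the identity make it positive semidefinite.
For $|S| \leq r/2$ we have $\sum_{i \in S, j \notin S} P_{ij} \geq \eta_0 |S|/(4D_0)$.
By Cheeger's inequality, the second eigenvalue of $P$ is bounded away from $1$ by an absolute constant.
Thus $P^\ell - J_r$ has norm at most $\lambda$ for some $\ell = O(\log(1/\lambda))$ independent of $r$.
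Let $\Psi$ list all compositions of $\ell$ members of $\Psi_0$, and put $\kappa = 2^{-\ell}$. Then $\Ex_{\psi \in \Psi} A_\psi = \kappa P^\ell$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:condenser}}

\begin{proof}[Proof of Theorem~\ref{thm:condenser}]
For $\theta \in (0,1/4)$, put $b = \log(1/\theta)$, take $\Psi$ and $\kappa$ from Lemma~\ref{lem:sampler} with $\lambda = b^{-2}$, and let $m = \lceil b^4/\kappa^2 \rceil$.
Both $m$ and $1/\kappa$ are bounded by a fixed polynomial in $\log(1/\theta)$.
We can therefore fix $\theta$, depending only on $\eps$, so that $3\theta < \eps/2$, $11\theta b \leq b^{-2}$, and
\begin{equation}\label{eq:theta}
\sqrt{8\theta m} + 2^{-\eps b^4/4} + \frac{6}{\eps b} + \frac{2b\,(8\theta m)^{1/4}}{\eps\kappa} \leq \frac{\eps}{4}.
\end{equation}
From now on, $r$ is sufficiently large in terms of these constants.

Write $x \in \Fset_2^{mr}$ as $(x^1,\ldots,x^m)$ with $x^a \in \Fset_2^r$.
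The first $m$ maps are $f_a(x) = x^a$.
The other maps are indexed by $\psi = (\psi_1,\ldots,\psi_m) \in \Psi^m$ and $v \in \Fset_2^m$, and are given by
\[ f_{\psi,v}(x)_j = \sum_{a:\, j \in \dom \psi_a} v_a\, x^a_{\psi_a(j)}, \qquad j \in [r]. \]
In total there are $c = m + (2|\Psi|)^m$ maps.
Let $(U_x)$ and $\rho$ be as in the theorem, and assume for contradiction that $K = \sum_x \dim U_x$ exceeds $2^{(\rho-\theta)mr} d$.

\medskip\noindent{\bf Step 1: A state.}
Together, the $c$ images of $(U_x)$ form a $c2^{\rho r}$-sparse family.
Apply to all subspaces the matrix $g$ that Lemma~\ref{lem:scaling} provides for this family.
We may then assume that for every $i \in [c]$, the projections $P^i_y$ onto the members of the image under $f_i$ satisfy $\sum_y P^i_y \preceq \frac{L}{2} I$, where $L = 4c2^{\rho r}$. Define
\[ N^i_y = \frac{1}{L} P^i_y + 2^{-r} \Big( I - \frac1L \sum_{y'} P^i_{y'} \Big) \qquad \text{and} \qquad M^i_y = \Ex_e\, N^i_{y+e}, \]
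where the bits of $e \in \Fset_2^r$ are independent and equal $1$ with probability $\theta$.
For each $i$, the matrices $M^i_y$ are positive definite and sum to $I$.
Since $1-\theta \geq 2^{-2\theta}$, we have $P^i_y \preceq L 2^{2\theta r} M^i_y$.
This says that $(M^i_y)^{-1/2} P^i_y$ has squared operator norm at most $L2^{2\theta r}$, and so $P^i_y (M^i_y)^{-1} P^i_y \preceq L 2^{2\theta r} I$.

Let $\omega_x$ be $1/K$ times the projection onto $U_x$.
This is a state with $H(X \mid E) \geq \log K - \log d$, and $\omega_x$ is supported in the range of $P^i_{f_i(x)}$ for every $i$.
Hence, for large $r$,
\begin{equation}\label{eq:state}
H(X \mid E) > (\rho-\theta)mr \qquad \text{and} \qquad \big\langle (M^i_{f_i(X)})^{-1} \big\rangle < 2^{(\rho+3\theta)r} \quad \text{for all } i \in [c].
\end{equation}
These strict inequalities are all that we use about $\omega$. After a small perturbation, we may thus assume that every $\omega_x$ is positive definite.

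For a fixed $i$, the matrices $\sigma_y = 2^{\log(\sum_x \omega_x) + \log M^i_y}$ have total trace at most one by Fact~\ref{fact:entropy}(\ref{it:lieb}).
Comparing them with the state of $f_i(X)$ by Fact~\ref{fact:entropy}(\ref{it:pinsker}), and then using Jensen's inequality, we get
\begin{equation}\label{eq:upper}
H(f_i(X) \mid E) \leq \big\langle -\log M^i_{f_i(X)} \big\rangle \leq (\rho+3\theta)r < (1-\eps/2)r.
\end{equation}
We will find a map $f_{\psi,v}$ that violates this bound.

\medskip\noindent{\bf Step 2: The cost of a bit.}
For $a \in [m]$ and a binary string $p$ of length at most $r$, let $M^a_p$ be the sum of $M^a_y$ over all $y$ with prefix $p$.
The noise $e$ guarantees that $\theta M^a_p \preceq M^a_{p'} \preceq M^a_p$ whenever $p'$ extends $p$ by one bit.
Define the {\em cost} of the $h$th bit of block $a$ by
\[ C^a_h(x) = \log M^a_{x^a_1 \cdots x^a_{h-1}} - \log M^a_{x^a_1 \cdots x^a_h}. \]
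By operator monotonicity, $0 \preceq C^a_h \preceq bI$. The average cost in block $a$ is
\[ T^a = \frac1r \sum_{h \in [r]} C^a_h = -\frac1r \log M^a_{x^a}. \]

Suppose that $Z$ consists of a prefix of each block of $X$, and that $B$ consists of further bits that extend these to longer prefixes.
Let $C_B$ be the sum of the costs of the bits of $B$. It is a function of the value $(z,s)$ of $(Z,B)$. Put
\begin{equation}\label{eq:sigma}
\sigma_{z,s} = 2^{\log \omega_z - C_B(z,s)}.
\end{equation}
The last bit of $B$ in a given block appears in the exponent only through its own cost.
We can thus sum over the bits of $B$ one at a time using Fact~\ref{fact:entropy}(\ref{it:lieb}), and conclude that $\sum_s \tr \sigma_{z,s} \leq \tr \omega_z$.
Fact~\ref{fact:entropy}(\ref{it:pinsker}) now gives
\begin{equation}\label{eq:slack}
\langle C_B \rangle - H(B \mid Z,E) = D\big((\omega_{z,s}) \,\|\, (\sigma_{z,s})\big) \geq \frac12 \Big( \sum_{z,s} \|\omega_{z,s} - \sigma_{z,s}\|_1 \Big)^2.
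\end{equation}

\medskip\noindent{\bf Step 3: Concentration of the costs.}
Choose $a \in [m]$ uniformly, and let $\xi \in [0,b]$ be the outcome of measuring $T^a$.
By~\eqref{eq:slack} with $Z$ empty and $B=X$, together with~\eqref{eq:state}, we have $\Ex\, \xi \geq \rho-\theta$.
By~\eqref{eq:state} and Markov's inequality, $\Pr[\xi > \rho+4\theta] \leq 2^{-\theta r}$.
For large $r$, it follows that $\Ex \max(\xi-\rho,0) \leq 5\theta$, and hence $\Ex |\xi-\rho| \leq 11\theta$. By convexity,
\begin{equation}\label{eq:average}
\Big\| \frac1m \sum_a T^a - \rho I \Big\|_\omega^2 \leq \Ex (\xi-\rho)^2 \leq 11\theta b \leq b^{-2}.
\end{equation}

For $\psi \in \Psi^m$ and $j \in [r]$, let $B_{\psi,j}$ consist of the bits $X^a_{\psi_a(j)}$ for all $a$ with $j \in \dom \psi_a$, and let $C_{\psi,j}$ be the sum of their costs.
Put $\mu = \kappa m \rho$, and note that $\eps b^4 \leq \eps\kappa m \leq \mu \leq m$.
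We claim that for uniform $\psi$ and $j$,
\begin{equation}\label{eq:variance}
\big( \Ex_{\psi,j} \|C_{\psi,j} - \mu I\|_\omega^2 \big)^{1/2} \leq b\sqrt m + m\kappa\lambda b + \frac{\kappa m}{b} \leq \frac{3\kappa m}{b}.
\end{equation}
The three terms come from the triangle inequality.
First, for fixed $j$, the function $C_{\psi,j}$ is a sum of $m$ independent terms of norm at most $b$. Its mean squared distance from $\Ex_\psi C_{\psi,j}$ is therefore at most $mb^2$.
Second, apply Lemma~\ref{lem:sampler} to each of the vector-valued functions $h \mapsto C^a_h$, whose mean is $T^a$.
It shows that the root mean square over $j$ of $\|\Ex_\psi C_{\psi,j} - \kappa \sum_a T^a\|_\omega$ is at most $m\kappa\lambda b$.
Third, $\|\kappa \sum_a T^a - \mu I\|_\omega \leq \kappa m/b$ by~\eqref{eq:average}.
The last inequality in~\eqref{eq:variance} uses the choice of $m$ and $\lambda$.

\medskip\noindent{\bf Step 4: The chain rule.}
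Fix $\psi$, and reveal the bits of $X$ in $r$ rounds.
In round $j$, first extend the revealed prefix of each block $a$ with $j \in \dom \psi_a$ to length $\psi_a(j)-1$.
Let $Z_{\psi,j}$ be everything revealed so far, and then reveal $B_{\psi,j}$.
Because the maps $\psi_a$ are monotone, no bit of $B_{\psi,j}$ has been revealed earlier.
After the last round, reveal all remaining bits.

Inequality~\eqref{eq:slack} applies to each of these $2r+1$ steps.
By the chain rule,~\eqref{eq:state}, and~\eqref{eq:upper}, its left-hand sides sum to
\[ r \sum_a \langle T^a \rangle - H(X \mid E) \leq 4\theta mr. \]
Let $\eta_{\psi,j}$ denote the distance $\sum_{z,s} \|\omega_{z,s} - \sigma_{z,s}\|_1$ for $(Z,B) = (Z_{\psi,j},B_{\psi,j})$. We obtain, for every $\psi$,
\begin{equation}\label{eq:eta}
\Ex_j\, \eta_{\psi,j}^2 \leq 8\theta m.
\end{equation}

\medskip\noindent{\bf Step 5: The parities.}
Fix $\psi$ and $j$, and take $(Z,B) = (Z_{\psi,j},B_{\psi,j})$.
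The $j$th bit of $f_{\psi,v}(X)$ is $v \cdot B$, where $v$ is restricted to the blocks that occur in $B$. Denote its bias by
\[ \beta_{\psi,v,j} = \sum_z \Big\| \sum_s (-1)^{v \cdot s} \omega_{z,s} \Big\|_1. \]
Apply Lemma~\ref{lem:hash} to the block diagonal matrices $\tau = \bigoplus_z \omega_z$ and $C_s = \bigoplus_z C_B(z,s)$, for which $\sigma_s$ is the direct sum of the matrices in~\eqref{eq:sigma}.
The operator norm of $C_s - \mu I$ is at most $mb$, so $V \leq \|C_{\psi,j} - \mu I\|_\omega^2 + (mb)^2 \eta_{\psi,j}$. Hence
\[ \Ex_v\, \beta_{\psi,v,j} \leq \eta_{\psi,j} + 2^{-\mu/4} + \frac{2}{\mu} \|C_{\psi,j} - \mu I\|_\omega + \frac{2mb}{\mu} \sqrt{\eta_{\psi,j}}. \]
By~\eqref{eq:variance} and~\eqref{eq:eta}, the average of the right-hand side over $\psi$ and $j$ is at most the left-hand side of~\eqref{eq:theta}.
There are therefore $\psi$ and $v$ with $\Ex_j\, \beta_{\psi,v,j} \leq \eps/4$.

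Let $Y = f_{\psi,v}(X)$. The bits $Y_1,\ldots,Y_{j-1}$ are functions of $Z_{\psi,j}$, so items~\ref{it:ssa} and~\ref{it:bit} of Fact~\ref{fact:entropy} yield
\[ H(Y \mid E) = \sum_j H(Y_j \mid Y_1,\ldots,Y_{j-1},E) \geq \sum_j H(Y_j \mid Z_{\psi,j},E) \geq \sum_j (1-2\beta_{\psi,v,j}) \geq (1-\eps/2)r. \]
This contradicts~\eqref{eq:upper}.
\end{proof}

\subsection{The Optimal Gap}

It remains to combine Proposition~\ref{prop:poly} with Theorem~\ref{thm:condenser}.

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
We may assume that $\eps \leq \delta_0$, where $\delta_0$ is the constant of Proposition~\ref{prop:poly}.
Let $\theta,m,c$ be given by Theorem~\ref{thm:condenser} for this $\eps$.
Put $\rho_j = 1-\eps-j\theta$, and let $J$ be the least index with $\rho_J \leq \eps$.
All of these depend only on $\eps$.
Apply Proposition~\ref{prop:poly} with $\beta = \eps/(2c^J)$ to obtain a graph $G_0$ on $\Fset_2^r$, with $r$ sufficiently large.
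For $0 \leq j<J$, let $G_{j+1} = G_j[f_1,\ldots,f_c]$, where the maps are those of Theorem~\ref{thm:condenser} with output length $m^j r$.
The graph $G_J$ has $n = 2^{m^J r}$ vertices and is computable in polynomial time.

Suppose that $\chif(G_0) \leq 2^{\beta r}$.
Fact~\ref{fact:pullback} gives $\chif(G_J) \leq 2^{\beta c^J r} \leq n^{\eps/2}$.
By the union bound, $\lfloor n^{\eps/2} \ln n \rfloor + 1$ independent samples from a fractional coloring cover all vertices with positive probability.
Hence $\chi(G_J) \leq n^{\eps}$.

Suppose instead that $\ap(G_0) \leq 2^{(1-\delta_0)r} \leq 2^{\rho_0 r}$.
If $j<J$ and $\ap(G_j) \leq 2^{\rho_j m^j r}$, then by Fact~\ref{fact:pullback}, every packing of $G_{j+1}$ satisfies the hypothesis of Theorem~\ref{thm:condenser} with $\rho = \rho_j \in [\eps,1-\eps]$.
Thus $\ap(G_{j+1}) \leq 2^{\rho_{j+1} m^{j+1} r}$.
By induction, $\ap(G_J) \leq n^{\rho_J} \leq n^{\eps}$.
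\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:parameters}]
A parameter lying between $n/\ap(G)$ and $\chi(G)$ is at most $n^{\eps}$ in the first case of Theorem~\ref{thm:packing} and at least $n^{1-\eps}$ in the second.
By~\eqref{eq:chain} with $k=1$, this proves Theorem~\ref{thm:main}.
Since $\alpha(G) \geq n/\chi(G)$, a parameter lying between $\alpha(G)$ and $\ap(G)$ is at least $n^{1-\eps}$ in the first case and at most $n^{\eps}$ in the second.
Applying both observations with $\eps/3$ in place of $\eps$ proves the corollary.
\end{proof}

\end{document}
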